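\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathpazo,fullpage,amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bW}{\mathbf W}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\KL}{KL}

\title{A computational gap for Planted Dense Subgraph in Semi-random Graphs}
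\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Semi-random models were introduced to test whether planted problems stay easy when an adversary controls most of the input. For planted clique, the known algorithms show that the adversary does not change the exponent of the threshold $\sqrt n$.

We study the planted dense subgraph problem in the Feige--Kilian model. A set $S$ of $k$ vertices has edge probability $1/2+\e$ inside it and $1/2$ to the other vertices. An adversary chooses the graph outside $S$, and a monotone adversary may add edges inside $S$ and delete edges leaving $S$. In the random model, $S$ can be recovered efficiently once $k\gg\sqrt n/\e$. In the semi-random model, the same size suffices information-theoretically.

Our main result is that the semi-random problem is polynomially harder. Assuming the hardness of detecting a noisy sparse vector planted in a random subspace, no polynomial-time algorithm succeeds when
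$\sqrt n/\e\ll k\ll\min\{\sqrt n/\e^{2},\,n^{4/7}/\e^{6/7}\}$.
This range is nonempty for every $\e=n^{-\gamma}$ with $0<\gamma<1/2$. The corresponding detection lower bound against low-degree polynomials is unconditional.

We also give a polynomial-time algorithm for $k\gg\sqrt n/\e^{7/4}$ and small $\gamma$ when the monotone adversary is absent. Thus, under the same assumption, changes that only strengthen the planted solution raise the threshold for efficient recovery by a polynomial factor.
\end{abstract}

\tableofcontents

\section{Introduction}

The densest $k$-subgraph problem asks for $k$ vertices of a graph $G=(V,E)$ that span as many edges as possible. It contains the clique problem and is therefore NP-hard. Its standard average-case version is the following.

\begin{definition}[Random planted model]\label{def:random}
Given $n,k,\e$, a graph on a set $V$ of $n$ vertices is generated with independent edges as follows.
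\begin{enumerate}
\item Fix any $S\subset V$ of size $k$.
\item Join each pair inside $S$ with probability $1/2+\e$.
\item Join each pair in $S\times(V\setminus S)$ with probability $1/2$.
\item Join each pair inside $V\setminus S$ with probability $1/2$.
\end{enumerate}
\end{definition}

The case $\e=1/2$ is planted clique \cite{AKS98}. In general the planted set creates an eigenvalue of order $k\e$, while the noise has norm of order $\sqrt n$. Efficient algorithms recover $S$ above the \emph{spectral threshold} $k\approx\sqrt n/\e$ \cite{CX16,HWX16}, also called the Kesten--Stigum threshold.

Feige and Kilian \cite{FK01} proposed to keep randomness only on the pairs that meet $S$. Feige \cite{Fei21} and Steinhardt \cite{Ste17} asked whether planted clique is any harder in such a model. Kumar, Louis and Paul \cite{KLP22} take the threshold of the random model as their benchmark for planted bipartite graphs, and approach it under a spectral assumption on the graph outside $S$. For cliques, the threshold of the random model has since been nearly matched with no such assumption \cite{BKS23,BBKS24,GW25}.

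For dense subgraphs, the spectral threshold is known to suffice information-theoretically against the adversary, up to logarithmic factors \cite{SCV18}. This coincidence, and the question ``does robustness imply tractability?'' of \cite{Ste17}, suggest that it might also suffice computationally. We show that it does not, under a hardness conjecture that involves neither graphs nor adversaries.

\subsection{Our models and results}

\begin{definition}[Semi-random model]\label{def:semi}
Carry out steps 1--3 of Definition~\ref{def:random}, and then the following.
\begin{enumerate}\setcounter{enumi}{3}
\item An adversary chooses the graph induced on $V\setminus S$.
\item A \emph{monotone adversary} adds any edges inside $S$ and deletes any edges between $S$ and $V\setminus S$.
\end{enumerate}
The adversaries act jointly and see all earlier choices. They may be randomized and are computationally unbounded.
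\end{definition}

For $\e=1/2$ this is the Feige--Kilian model for cliques. Without step 5 it is the semi-random planted dense subgraph model of \cite{Ste17}, the undirected form of a model of \cite{CSV17}. Step 4 can create about $n/k$ copies of the planted structure. As usual, we therefore say that an algorithm \emph{recovers} $S$ if it outputs at most $2n/k$ sets, one of which is exactly $S$.

Throughout, $\e=n^{-\gamma}$ and $k=\lfloor n^\kappa\rfloor$ for constants $\gamma,\kappa$, and $\ll$ indicates a gap of a polynomial factor. The next statement is a variant of bounds in \cite{SCV18,Ste17,BKS23}. We prove it in Appendix~\ref{app:prune}.

\begin{observation}\label{obs:prune}
Let $k\gg\sqrt n/\e$ in Definition~\ref{def:semi}. With high probability, any list of $k$-sets that contains $S$ can be pruned, in time polynomial in $n$ and its length, to at most $2n/k$ sets that still include $S$. In particular, $S$ can be recovered in exponential time.
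\end{observation}

Our main result says that polynomial time is not enough.

\begin{theorem}[Informal version of Theorem~\ref{thm:hard}]\label{thm:hard-informal}
Assume the planted sparse vector conjecture (Conjecture~\ref{conj:psv}). If $0<\gamma<1/2$ and
\[
\frac{\sqrt n}{\e}\ \ll\ k\ \ll\ \min\Big\{\frac{\sqrt n}{\e^2},\ \frac{n^{4/7}}{\e^{6/7}}\Big\},
\]
then no polynomial-time algorithm recovers $S$ in Definition~\ref{def:semi}, or even finds some $k$-set of edge density at least $1/2+\e/2$.
\end{theorem}

There is thus a gap at every size $k=n^\kappa$ with $1/2<\kappa<1$. Proposition~\ref{prop:lowdeg} gives an unconditional detection lower bound, in the same range, against polynomials of degree $n^{\Omega(1)}$.

B{\l}asiok, Buhai, Kothari and Steurer \cite{BBKS24} raised the possibility that a monotone adversary shifts the computational threshold of a natural estimation problem. To exhibit such a shift we need an algorithm for the model without step 5 that works inside the range of Theorem~\ref{thm:hard-informal}.

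\begin{theorem}[Informal version of Theorem~\ref{thm:alg}]\label{thm:alg-informal}
For every $c>7/4$ and all sufficiently small $\gamma>0$, a deterministic polynomial-time algorithm recovers $S$ in Definition~\ref{def:semi} without step 5 whenever $k\ge\sqrt n/\e^{c}$.
\end{theorem}

For $k=\sqrt n/\e^c$ with $7/4<c<2$ and small $\gamma$, we obtain the following picture.

\begin{center}
\begin{tabular}{lll}
\toprule
Graph on $V\setminus S$ & Without monotone changes & With monotone changes\\
\midrule
Random & polynomial time \cite{CX16} & polynomial time \cite{FK01,HWX16}\\
Adversarial & polynomial time (Theorem~\ref{thm:alg-informal}) & hard (Theorem~\ref{thm:hard-informal})\\
\bottomrule
\end{tabular}
\end{center}

We do not determine the exact computational threshold in either cell of the last row. The lower bound needs a polynomially small bias, so it does not apply to planted cliques, independent sets or induced bipartite graphs.

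\subsection{Related Work}

\paragraph{Semi-random cliques and independent sets.}
The size of the planted set needed by efficient algorithms went from $\Omega(n)$ \cite{FK01} to about $n^{2/3}$ \cite{CSV17,MMT20}, and then to $n^{1/2+\delta}$ for every $\delta>0$ \cite{BKS23}. Without monotone deletions, a greedy algorithm based on entrywise products of rows works for $k=\Omega(\sqrt{n\log n})$ \cite{BBKS24,GW25}. The low-degree lower bounds in \cite{BKS23} concern a biclique certification problem that their algorithm uses, and do not rule out recovery by other methods. Planted bipartite and dense subgraphs with restrictions on the outside graph are studied in \cite{KLP22,KL20}.

\paragraph{Semi-random communities.}
Write $\alpha=k/n$. The spectral threshold is $n\e^2\approx\alpha^{-2}$. The efficient algorithms of \cite{CSV17,CMY20} allow an arbitrary outside graph and need $n\e^2\gtrsim\alpha^{-3}$, that is, $k\gtrsim(n/\e)^{2/3}$. For $\kappa\ge5/8$, Theorem~\ref{thm:hard-informal} says that an exponent of at least $7/3$ is necessary in Definition~\ref{def:semi}.

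\paragraph{The cost of a monotone adversary.}
Moitra, Perry and Wein \cite{MPW16} showed that a monotone adversary moves the information-theoretic threshold of the block model by a constant factor. Brennan and Bresler \cite{BB20} showed, under a planted clique assumption, that it makes the \emph{detection} of a dense subgraph hard up to the spectral threshold. Our lower bound holds above that threshold.

\paragraph{Techniques.}
Hiding a solution in a large eigenspace is known as spectral planting \cite{BKW20}. Planted sparse vectors serve as hard instances for adversarially perturbed sparse PCA in \cite{DKNS20}. Letting an adversary imitate a distribution from outside the model appears in \cite{Ste17,BB20}. Our new step is a transportation argument showing that a Feige--Kilian adversary can carry out spectral planting. The last step of our algorithm adapts the products of rows from \cite{BBKS24}.

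\subsection{Preliminaries}

\paragraph{Notation.}
We write $\norm{\cdot}$ for the Euclidean and operator norms, $\norm{\cdot}_F$ for the Frobenius norm, and $\circ$ for the entrywise product. For $T\subseteq V$, $\one_T$ is its indicator vector and $\Pi_T=\diag(\one_T)$. A $k$-set is \emph{dense} if it spans at least $(1/2+\e/2)\binom k2$ edges. High probability means probability $1-o(1)$. Linear algebra and Gaussian sampling are performed over the reals. Standard inequalities are collected in Appendix~\ref{app:facts}.

\begin{definition}[Planted sparse vector]\label{def:psv}
Fix $\sigma\in(0,1)$. Given $n,d,\rho$, put $h=\sqrt{(1-\sigma^2)/\rho}$. We observe $M\in\R^{n\times d}$ drawn from one of two distributions.
\begin{itemize}
\item Under $H_0$, the entries of $M$ are independent standard Gaussians.
\item Under $H_1$, $M=[\,y,g^{(1)},\dots,g^{(d-1)}\,]\,O$ with $y=h\chi+\sigma g^{(0)}$. Here the $g^{(l)}$ are standard Gaussian vectors and $O$ is a uniformly random orthogonal matrix. Each $\chi_i$ equals $1$ or $-1$ with probability $\rho/2$ each, and $0$ otherwise. All these choices are independent.
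\end{itemize}
\end{definition}

\begin{conjecture}[Planted sparse vector conjecture]\label{conj:psv}
There is a constant $\sigma\in(0,1)$ with the following property. For all constants $a\in(0,1/2)$ and $\delta>0$, if $\rho=\Theta(n^{-a})$ and $n^{1/2+\delta}/\rho\le d\le n^{1-\delta}$, then no randomized polynomial-time algorithm distinguishes $H_0$ from $H_1$ with error $o(1)$.
\end{conjecture}

Mao and Wein \cite{MW21} identified the threshold $\rho d\approx\sqrt n$ through a spectral algorithm and matching low-degree lower bounds. They conjecture it for Bernoulli--Gaussian vectors, and state that they also expect it for the noisy Bernoulli--Rademacher vectors used here. Conjecture~\ref{conj:psv} is the detection form of the latter statement. The noise is needed, since lattice reduction solves the case $\sigma=0$ \cite{DK22,ZSWB22}.

\subsection{Proof Overview}

\paragraph{Hiding the planted set in an eigenspace.}
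Above the spectral threshold, $S$ creates a large eigenvalue whatever the adversary does. We hide it among $d$ others of the same size. Given the rows $v_i$ of $M$, we threshold $b\ip{v_i,v_j}+\text{noise}$ to form a graph. With $b\approx\e k/n$, the set $S=\{i:\chi_i=1\}$ gets a bias of order $\e$. The construction needs $b^2d\ll1$, and hardness needs $d\gg n^{3/2}/k$. These are compatible when $k\ll\sqrt n/\e^2$.

\paragraph{Making the graph a legal instance.}
The $d-1$ decoy directions make the edges at $S$ dependent. Conditioned on the decoys, they perturb each entry by $b\sqrt d$, which is far more than $\e$. However, a single decoy is nearly undetectable from the $k$ rows of $S$ alone. Talagrand's inequality turns this into a bound in transportation distance, and these bounds add over the decoys. Rotational invariance then spreads the displacement evenly over the entries. In the end each entry at $S$ is within $o(\e)$ of an independent Gaussian, and the monotone adversary absorbs the difference.

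\paragraph{Beating $\sqrt n/\e^2$ without monotone changes.}
Let $P$ project onto the large eigenvalues of the graph, and let $\lambda\approx k\e/\sqrt n$. Applied to isotropic noise, $P$ improves the signal-to-noise ratio by a factor $\lambda$. Applying it again gains nothing unless the noise is scrambled first. Multiplying entrywise by the row of a guessed vertex of $S$ scrambles the noise and costs a factor $\e$. Alternating the two operations gains $\lambda\e$, which exceeds $1$ only for $k\gtrsim\sqrt n/\e^2$.

Instead, we take two independent copies of the statistic, indexed by vertices $j$ and $j'$, and multiply their product by the sign of the pair $\{j,j'\}$. This scrambles both copies for a single factor $\e$. Alternating this step with a guess gains $\lambda^2\e^{3/2}$ per copy, which gives the exponent $7/4$.

\section{Hardness of recovery in the semi-random model}\label{sec:hard}

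\begin{theorem}[Formal version of Theorem~\ref{thm:hard-informal}]\label{thm:hard}
Assume Conjecture~\ref{conj:psv}. Let $0<\gamma<1/2$ and
\[
\frac12+\gamma<\kappa<\min\Big\{\frac12+2\gamma,\ \frac{4+6\gamma}{7}\Big\}.
\]
No randomized polynomial-time algorithm finds a dense $k$-set with high probability for every choice of $S$ and of the adversaries in Definition~\ref{def:semi}. The same holds for outputting a list, of any polynomial size, that contains $S$.
\end{theorem}

\subsection{The reduction}

In this section, for a small constant $\delta>0$, we set
\[
\alpha=\frac kn,\quad \lambda=\frac{k\e}{\sqrt n},\quad \rho=3\alpha,\quad
d=\Big\lceil\frac{n^{1/2+\delta}}{\rho}\Big\rceil,\quad
b=\frac{6\e}{h^2}=\Theta\Big(\frac{\lambda}{\sqrt n}\Big),\quad s=\sqrt{1-(d-1)b^2}.
\]
The three inequalities on $\kappa$ say that $\lambda\gg1$, $\e^2k\ll\sqrt n$ and $\lambda^6\alpha\ll1$. Since $b^2d=\Theta(\e^2kn^{\delta-1/2})$, we can choose $\delta$ so that
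\begin{equation}\label{eq:params}
b^2d\le n^{-4\delta},\qquad \e\le n^{-2\delta},\qquad \lambda^3\sqrt\alpha\le n^{-3\delta}.
\end{equation}
The first of these gives $d\le n^{1-\delta}$, so Conjecture~\ref{conj:psv} applies.

For a matrix $M$ with rows $v_1,\dots,v_n$, draw independent standard Gaussians $\zeta_{ij}$ for the pairs $\{i,j\}$. Let $G(M)$ be the graph in which
\begin{equation}\label{eq:graph}
\{i,j\}\text{ is an edge}\iff b\ip{v_i,v_j}+s\zeta_{ij}>\e .
\end{equation}

\begin{lemma}\label{lem:null}
Under $H_0$, the graph $G(M)$ has a dense $k$-set with probability $o(1/n)$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:norm}, with probability at least $1-n^{-k}$, any $k$ rows of $M$ have norm $O(\sqrt d+\sqrt{k\log n})$. This is at most $1/b$, by \eqref{eq:params} and $b^2k=O(\lambda^2\alpha)$.

Fix a $k$-set and expose its vertices one at a time. Stop if the matrix $A$ of exposed rows has $b\norm A>1$. Otherwise let $X$ be the number of edges from the next vertex $j$ to the exposed ones. Given the past, the left side of the inequality in \eqref{eq:graph} is symmetric about $0$, so each of these edges has probability at most $1/2$. Given also $v_j$, $X$ is a sum of at most $k$ independent indicators. Its mean is a Lipschitz function of $v_j$ with constant $O(b\norm A\sqrt k)=O(\sqrt k)$. Hence, given the past, $X-\E X$ is subgaussian with variance proxy $O(k)$.

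It follows that the set is dense, without the process stopping, with probability $\exp(-\Omega(\e^2k^2))$. Since $\e^2k=\lambda^2/\alpha=n^{\Omega(1)}$, a union bound over the at most $n^k$ sets finishes the proof.
\end{proof}

\subsection{Coupling the rows of $S$ with independent Gaussians}

Under $H_1$ we have
\begin{equation}\label{eq:split}
b\ip{v_i,v_j}+s\zeta_{ij}=by_iy_j+Y_{ij},\qquad\text{where }\ Y_{ij}=b\sum_{l=1}^{d-1}g^{(l)}_ig^{(l)}_j+s\zeta_{ij}.
\end{equation}
The array $Y$ is independent of $y$. This subsection proves the following.

\begin{proposition}\label{prop:coupling}
Fix $S\subset V$ with $k\le|S|\le2k$. The array $Y$ can be coupled with independent standard Gaussians $Y^*_{ij}$, one for each pair $\{i,j\}$ meeting $S$, so that $\max|Y_{ij}-Y^*_{ij}|=o(\e)$ with high probability.
\end{proposition}

Constant factors do not matter here, so in the proof we write $k$ for $|S|$. Let $\mathcal E$ be the space of pairs $(A,B)$ with $A$ a symmetric $k\times k$ matrix and $B\in\R^{k\times(n-k)}$. We give it the inner product $\frac12\tr(AA')+\tr(B^TB')$. Its dimension is $N=k(k+1)/2+k(n-k)$. Let $\Gamma$ be a standard Gaussian vector in $\mathcal E$. The entries of $\Gamma$ that correspond to pairs $\{i,j\}$ meeting $S$ are independent standard Gaussians. Let
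\[
R=(xx^T-I,\ xz^T)\in\mathcal E,
\]
where $x\in\R^k$ and $z\in\R^{n-k}$ are independent and uniform on the spheres of radii $\sqrt k$ and $\sqrt{n-k}$. Then $\norm R^2=N-k$. Finally, let $\mathcal W$ be the quadratic Wasserstein distance for the norm
\[
\norm{(A,B)}_\star^2=\frac{\norm A_F^2}{k^2}+\frac{\norm B_F^2}{nk}.
\]

\begin{lemma}\label{lem:one}
If $a=\Theta(b)$, then $\mathcal W\big(aR+\sqrt{1-a^2}\,\Gamma,\ \Gamma\big)=O(\lambda^4\alpha/\sqrt{nk})$.
\end{lemma}
\begin{proof}
We bound the divergence by a second moment computation, as is usual for spiked matrices \cite{PWBM18}. Let $p_m$ be the density of $\mathcal N(m,1-a^2)$ and $p$ that of $\mathcal N(0,1)$. Completing the square gives
\[
\int\frac{p_mp_{m'}}{p}=\frac1{\sqrt{1-a^4}}\exp\Big(\frac{2mm'-a^2(m^2+m'^2)}{2(1-a^4)}\Big).
\]
Let $L$ be the likelihood ratio of $aR+\sqrt{1-a^2}\,\Gamma$ with respect to $\Gamma$, and put $c=a^2/(1-a^4)$. With $R'$ an independent copy of $R$, we get
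\begin{equation}\label{eq:second}
\E L(\Gamma)^2=(1-a^4)^{-N/2}\,e^{-a^2c(N-k)}\ \E e^{c\ip{R,R'}}.
\end{equation}
Put $t=ck=\Theta(\lambda^2\alpha)$ and $w=c^2k(n-k)=\Theta(\lambda^4\alpha)$. Both tend to $0$. The logarithm of the product of the first two factors in \eqref{eq:second} is
\[
-\tfrac12c^2N+O(c^2k+c^4N)=-\tfrac w2-\tfrac{t^2}4+O(c^2k).
\]
Next, $\ip{R,R'}=\frac12(\ip{x,x'}^2-k)+\ip{x,x'}\ip{z,z'}$. By Fact~\ref{fact:sphere}, the even moments of $\ip{x,x'}$ and $\ip{z,z'}$ are at most those of Gaussians with variances $k$ and $n-k$. Integrating first over $z,z'$ and then over $x,x'$ gives
\[
\E e^{c\ip{R,R'}}\le e^{-t/2}\,\E\exp\Big(\frac{(t+w)\ip{x,x'}^2}{2k}\Big)\le\frac{e^{-t/2}}{\sqrt{1-t-w}}
=\exp\Big(\frac w2+\frac{t^2}4+O(tw+w^2+t^3)\Big).
\]
The leading terms cancel. Also $c^2k=t^2/k=O(t^3)$, because $k\ge\sqrt n$. Since $\KL\le\log\E L(\Gamma)^2$, the divergence of the full pair is $O(w^2)$. The same computation for the symmetric block alone, in which $w$ is replaced by $0$, shows that its divergence is $O(t^3)$.

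Couple the symmetric blocks using Talagrand's inequality (Fact~\ref{fact:talagrand}). Given these blocks, use the inequality again to couple the conditional law of the rectangular block with a standard Gaussian. This Gaussian is independent of the symmetric blocks. By the chain rule, the expected conditional divergence is at most the divergence of the full pair. Hence
\[
\mathcal W^2=O\Big(\frac{t^3}{k^2}+\frac{w^2}{nk}\Big)=O\Big(\frac{\lambda^6\alpha^2+\lambda^8\alpha^2}{nk}\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Rescale the restrictions of $g^{(l)}$ to $S$ and to $V\setminus S$ to have norms $\sqrt k$ and $\sqrt{n-k}$. They define independent copies $R_1,\dots,R_{d-1}$ of $R$. The rescaling changes $Y_{ij}$ by $b$ times a sum of $d-1$ independent symmetric terms. With high probability all these terms are at most $(\log n)^2/\sqrt k$ in absolute value. By Hoeffding's inequality, every $Y_{ij}$ changes by at most $b\sqrt{d/k}\,(\log n)^3$ with high probability. This is $o(\e)$, as $b^2d/k=O(\e^2n^{\delta-1/2})$.

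After rescaling, the $Y_{ij}$ are the corresponding entries of $X_{d-1}$, where
\[
X_l=b(R_1+\dots+R_l)+s_l\Gamma,\qquad s_l=\sqrt{1-lb^2}.
\]
To compare $X_l$ with $X_{l+1}$, keep $R_1,\dots,R_l$ the same and apply Lemma~\ref{lem:one} with $a=b/s_l$. The triangle inequality and \eqref{eq:params} give
\[
\mathcal W(X_{d-1},\Gamma)=O\Big(\frac{d\lambda^4\alpha}{\sqrt{nk}}\Big)=O\big(\e n^{\delta}\lambda^3\sqrt\alpha\big)=O(\e n^{-2\delta}).
\]
So there is a coupling whose difference $(A,B)$ satisfies $\norm{(A,B)}_\star\le\e n^{-\delta}$ with high probability.

Both laws are invariant under $(A,B)\mapsto(O_1AO_1^T,O_1BO_2^T)$ for orthogonal $O_1,O_2$. Apply this map to both sides of the coupling, with fresh uniformly random $O_1,O_2$. An off-diagonal entry of $O_1AO_1^T$ is $u^TAu'$ for a uniformly random orthonormal pair $u,u'$. We use Fact~\ref{fact:sphere} twice, first for $u'$ in $u^\perp$ and then for the coordinates of $u$ in an eigenbasis of $A$. With probability $1-n^{-5}$,
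\[
|u^TAu'|\le O\big(\sqrt{\log n/k}\big)\norm{Au}\le O(\log n/k)\norm A_F .
\]
In the same way, each entry of $O_1BO_2^T$ is $O(\log n/\sqrt{nk})\norm B_F$. Hence all the relevant entries of the difference are $O(\e n^{-\delta}\log n)$ with high probability.
\end{proof}

\subsection{Action of Adversary}

\begin{lemma}\label{lem:legal}
Fix $S$ with $k\le|S|\le2k$. Fix $y$ with $|y_i-h|\le\log n$ for $i\in S$ and $y_j\le\log n$ for $j\notin S$. Then the graph defined by \eqref{eq:graph} and \eqref{eq:split} is within total variation distance $o(1)$ of an instance of Definition~\ref{def:semi} with planted set $S$.
\end{lemma}
\begin{proof}
Take $Y^*$ from Proposition~\ref{prop:coupling}. Define $q$ by $\Pr[\mathcal N(0,1)>-q]=1/2+\e$, so that $q\le3\e$ for large $n$. Let $G^*$ contain the pairs inside $S$ with $Y^*_{ij}>-q$ and the pairs across the cut with $Y^*_{ij}>0$. Then $G^*$ has exactly the law produced by steps 2 and 3.

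Recall that $bh^2=6\e$ and $h=n^{\Omega(1)}$. Suppose that $\max|Y_{ij}-Y^*_{ij}|=o(\e)$. Inside $S$ we have $by_iy_j+Y_{ij}\ge Y^*_{ij}+6\e-o(\e)$, so every edge of $G^*$ is an edge of $G$. Across the cut we have $by_iy_j+Y_{ij}\le Y^*_{ij}+o(\e)$, so every edge of $G$ is an edge of $G^*$. Thus, with high probability, $G$ can be obtained from $G^*$ by steps 4 and 5.

The adversary samples $G$ from its conditional law given $G^*$. It outputs $G$ if this is a legal modification, and $G^*$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The set $S$ is dense with high probability, so a list containing it yields a dense $k$-set. Suppose then that a polynomial-time algorithm finds a dense $k$-set. Given $M$, let $M_t$ be obtained by replacing the first $t$ rows with fresh standard Gaussian rows. Run the algorithm on $G(M_t)$ for $t=0,\dots,n$, and answer $H_1$ if it ever finds a dense $k$-set.

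Under $H_0$, this happens with probability $o(1)$ by Lemma~\ref{lem:null}.

Under $H_1$, with high probability between $k$ and $2k$ indices have $\chi_i=1$. So for some $t$, depending only on $\chi$, the set $S=\{i>t:\chi_i=1\}$ has size exactly $k$. The matrix $M_t$ still has the form $[\,y,g^{(1)},\dots,g^{(d-1)}\,]\,O$, where $y_1,\dots,y_t$ are now standard Gaussians. With high probability $y$ satisfies the hypothesis of Lemma~\ref{lem:legal}, and so the algorithm succeeds on $G(M_t)$. This contradicts Conjecture~\ref{conj:psv}.
\end{proof}

By Lemmas~\ref{lem:null} and~\ref{lem:legal}, $G(M)$ has no dense $k$-set under $H_0$, and is a semi-random instance with $k\le|S|\le2k$ under $H_1$, up to events of probability $o(1)$. Low-degree polynomials cannot separate the two cases.

\begin{proposition}\label{prop:lowdeg}
Let $\gamma,\kappa$ be as in Theorem~\ref{thm:hard}. Unconditionally, every polynomial $f$ of degree at most $n^{\delta/10}$ in the edge indicators of $G(M)$ satisfies
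$|\E_{H_1}f-\E_{H_0}f|\le o(1)\cdot(\E_{H_0}f^2)^{1/2}$.
\end{proposition}

The proof is in Appendix~\ref{app:lowdeg}. Such a bound is evidence of hardness, but does not by itself rule out all efficient algorithms; see \cite{JV26}.

\section{Exact recovery without the monotone adversary}\label{sec:alg}

\begin{theorem}[Formal version of Theorem~\ref{thm:alg-informal}]\label{thm:alg}
For every $\xi>0$ there is $\gamma_0>0$ such that the following holds for $0<\gamma<\gamma_0$ and $k\ge\sqrt n\,\e^{-7/4-\xi}$. Given a graph from Definition~\ref{def:semi} without step 5, Algorithm~\ref{alg:main} runs in polynomial time and recovers $S$ with high probability.
\end{theorem}

Let $Z$ be the $\pm1$ adjacency matrix with zero diagonal, and let $Z_a$ be its $a$th row, viewed as a column vector. In this section we put
\[
\mu=2\e,\qquad \lambda=k\mu/\sqrt n\ \ge\ \mu^{-3/4-\xi},\qquad \eta=n^{-1/5}.
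\]
Exponents written as $O(1)$ depend only on $\xi$. We choose $\gamma_0$ so small that each of the finitely many expressions $\eta\mu^{-O(1)}$ below is $o(1)$.

For $a$ uniform in $S$, let $g=\E_aZ_a$ and $C=\E_aZ_aZ_a^T$. Let $\Xi=Z\Pi_S-\mu\one_S\one_S^T$. The adversary has no influence on $g$, $C$ or $\Xi$. By Hoeffding's inequality and Fact~\ref{fact:norm}, the following hold with high probability.
\begin{itemize}
\item[(P1)] $|g_j-\mu\one_S(j)|\le\eta$ for all $j$, and $|C_{jl}-\mu^2\one_S(j)\one_S(l)|\le\eta$ for all $j\ne l$.
\item[(P2)] $\norm\Xi=O(\sqrt n)$, and any $k$ rows of $\Xi$ have norm $O(\sqrt{k\log n})$.
\end{itemize}
From now on we fix a graph with these properties. All expectations are over vertices drawn uniformly from $S$. The algorithm finds such vertices by enumeration.

\subsection{Recovering $S$ from a weakly correlated vector}

Call a nonzero vector $f\in\R^V_{\ge0}$ a \emph{hint} if $\ip{f,\one_S}\ge\mu^{-8}\norm f$. A hint may depend on the graph in any way.

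\begin{lemma}\label{lem:finish}
Given a hint, a list containing $S$ can be computed in time $n^{O(1/\gamma)}$.
\end{lemma}
\begin{proof}
Normalize so that $\norm f=1$, and let $F=\ip{f,\one_S}\ge\mu^{-8}$. For $i\in V$ and a uniformly random $\beta\in S^5$, let
\[
t_i(\beta)=\sum_jf_jZ_{ij}\prod_{s=1}^5Z_{\beta_sj}.
\]
We use (P1), $\eta^5=1/n$ and $\norm f_1^2\le n$. They give
\begin{align*}
\E t_i&=\sum_jf_jZ_{ij}g_j^5=\mu^6F\,\one_S(i)+\mu^5(\Xi f)_i+O(1+\eta F),\\
\operatorname{Var}t_i&\le\sum_{j,l}f_jf_l\,|C_{jl}^5-g_j^5g_l^5|=O(1+\eta F^2).
\end{align*}
In the variance, the terms with $j=l$ or with an index outside $S$ contribute $O(1)$, and the others contribute $O(\eta F^2)$. The error term in the mean is $o(\mu^6F)$.

By Chebyshev's inequality, $|t_i-\E t_i|>\mu^6F/10$ with probability $O(\mu^4)$. For the median of $2\lceil1/\gamma\rceil+1$ independent samples, this probability is $o(1/n)$. So for some choice of the samples, the median is within $\mu^6F/10$ of $\E t_i$ for every $i$. We try all choices from $V$.

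Let $B=\{i:|(\Xi f)_i|\ge\mu F/10\}$. By (P2), $\min\{|B|,k\}\,(\mu F)^2=O(k\log n)$, so $|B|=o(\mu k)$. For the right samples, every vertex of $S\setminus B$ has a larger median than every vertex outside $S\cup B$. Hence the set $T$ of the $k$ vertices with the largest medians satisfies $|T\triangle S|\le2|B|$. For every $i$ we then have $\sum_{j\in T}Z_{ij}=kg_i+o(\mu k)$. By (P1), $S=\{i:\sum_{j\in T}Z_{ij}\ge\mu k/2\}$.
\end{proof}

If $k\ge\sqrt n\mu^{-8}$, then $\one_V$ is a hint. We therefore assume that $k<\sqrt n\mu^{-8}$. This implies $\lambda\le\mu^{-7}$ and $k\le\eta n$.

We will obtain a hint from a tensor $\Phi\in\R^{V^t}$. Its \emph{slices} are the vectors $j\mapsto\norm{\Phi(j_1,\dots,j_{s-1},j,\cdot)}_F$, for $1\le s\le t$ and $j_1,\dots,j_{s-1}\in V$.

\begin{lemma}\label{lem:slice}
If $\ip{\Phi,\one_S^{\otimes t}}>\mu^{-8t}\norm\Phi_F$, then some slice of $\Phi$ is a hint.
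\end{lemma}
\begin{proof}
Let $A_s=\sum_{j_1,\dots,j_s\in S}\norm{\Phi(j_1,\dots,j_s,\cdot)}_F$. If no slice is a hint, then $A_s\le\mu^{-8}A_{s-1}$ for all $s$. But $A_0=\norm\Phi_F$ and $A_t\ge\ip{\Phi,\one_S^{\otimes t}}$.
\end{proof}

\subsection{Decorrelating the columns using an LP}

The adversary can make columns of $Z$ strongly correlated, but it cannot do so on the rows of $S$. In the spirit of the reweighting methods of \cite{CSV17}, we look for a well spread distribution on rows with the same property:
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{maximize }\ &\phi(x)=\sum_j\min\{x_j,1/(8n)\}\\
\text{subject to }\ &x\ge0,\quad\sum_ax_a=1,\quad\Big|\sum_ax_aZ_{aj}Z_{al}\Big|\le\eta+kx_j\ \ \text{for all }j\ne l .
\end{aligned}
\end{equation}
For an optimal $x$, let $U_0=\{j:x_j>\eta/k\}$ and $U=\{j:1/(16n)<x_j\le\eta/k\}$.

\begin{lemma}\label{lem:lp}
Either $\one_{U_0}$ is a hint, or $|U\cap S|\ge k/2$.
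\end{lemma}
\begin{proof}
By (P1), $\one_S/k$ is feasible. Hence so is $x'=(1-s)x+s\one_S/k$ with $s=k/(16n)$. If $q$ vertices of $S$ have $x_j\le1/(16n)$, then
\[
\phi(x)\ge\phi(x')\ge(1-s)\phi(x)+q/(16n).
\]
Since $\phi\le1/8$, we get $q\le k/8$. This proves the lemma unless $|U_0\cap S|\ge k/4$. In that case $|U_0|\le k/\eta$ gives $\ip{\one_{U_0},\one_S}/\norm{\one_{U_0}}\ge\sqrt{k\eta}/4\ge\mu^{-8}$.
\end{proof}

Assume that $S'=U\cap S$ has size $k'\ge k/2$, and put $u=\one_{S'}/\sqrt{k'}$. Let $W=\Pi_UZ\Pi_U$, and let $P$ be the orthogonal projection onto the eigenvectors of $W$ with eigenvalue at least $k\mu/4$. The matrix $\Lambda=\sum_ax_a\Pi_UZ_aZ_a^T\Pi_U$ is positive semidefinite. The definition of $U$ and the bound $P\preceq16W^2/(k\mu)^2$ give
\begin{equation}\label{eq:Lambda}
\Lambda_{jj}\le1,\qquad|\Lambda_{jl}|\le2\eta\ \ (j\ne l),\qquad W^2\preceq16n\Lambda,\qquad P\preceq\omega\Lambda,\quad\text{where }\omega=256/\lambda^2 .
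\end{equation}

\subsection{Amplifying the signal using two copies}

Let $\Delta_m$ be the diagonal matrix, indexed by $V^m\times V^m$, whose entry at $(J,J')$ is $\prod_{s=1}^mW_{J_sJ'_s}$. Let $D_m=\bigotimes_{s=1}^m\diag(Z_{a_s})$, where the \emph{guesses} $a_1,\dots,a_m$ are independent and uniform in $S$. For $0\le i\le r=\lceil17/\xi\rceil$ we define a random $n^{2^i}\times n^{2^i}$ matrix $X_i$ by
\begin{equation}\label{eq:rec}
X_0=P,\qquad X_{i+1}=P^{\otimes2m}\,D_{2m}\,P^{\otimes2m}\,\Delta_m\,(X_i\otimes X_i')\qquad(m=2^i).
\end{equation}
Here $X_i'$ is an independent copy of $X_i$, and $D_{2m}$ uses fresh guesses. Thus $\norm{X_i}\le1$, the rows and columns of $X_i$ are supported on $U^{2^i}$, and $X_r$ depends on $r2^r$ guesses.

\begin{algo}\label{alg:main}
The input is a graph $G$ together with $k$ and $\e$.
\begin{enumerate}
\item Solve \eqref{eq:lp}, and compute $U_0$, $W$ and $P$.
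\item Compute $X_r$ for every assignment of vertices of $V$ to the guesses.
\item Run the procedure of Lemma~\ref{lem:finish} on $\one_V$, on $\one_{U_0}$, and on every slice of every $X_r$.
\item Prune the union of the resulting lists as in Observation~\ref{obs:prune}.
\end{enumerate}
\end{algo}

We first compute the signal carried by $X_i$.

\begin{lemma}\label{lem:gadget}
The matrix $T=(\Pi_{S'}P)^{\otimes2}\,\Delta_1\,(P\Pi_{S'})^{\otimes2}$ satisfies $\norm{T-\mu(uu^T)^{\otimes2}}=o(\mu)$.
\end{lemma}
\begin{proof}
By (P2), $\norm{W\Pi_{S'}-k'\mu uu^T}=O(\sqrt n)$. The eigenvalues of $W$ on the kernel of $P$ are at distance at least $k\mu/4$ from $k'\mu$, so $\norm{u-Pu}=O(1/\lambda)$. For a unit vector $v\perp u$ supported on $S'$, we have $\norm{Pv}\le4\norm{Wv}/(k\mu)=O(1/\lambda)$. Hence $P\Pi_{S'}=uu^T+K$ with $\norm K=O(1/\lambda)$.

Substitute this for the four factors in $T$ and expand. Let $h_j=\sum_lW_{jl}u_l^2=(Wu)_j/\sqrt{k'}$.
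\begin{itemize}
\item The term without $K$ is $(uu^T)^{\otimes2}$ times $u^T\diag(h)u=u^TWu/k'=\mu+O(\mu/\lambda)$.
\item A term with one $K$ equals $(uu^T\diag(h)K)\otimes uu^T$, up to transposing and swapping the factors. Since $\norm{\diag(h)u}\le\norm{Wu}/k'=O(\mu)$, its norm is $O(\mu/\lambda)$.
\item Every other term has norm $O(\lambda^{-2})=O(\mu^{3/2})$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:signal}
For $i\le r$ and $m=2^i$, we have $\E\ip{X_i,\one_S^{\otimes2m}}=(1+o(1))\,(k'\mu^{3i/2})^m$.
\end{lemma}
\begin{proof}
Let $s_i=\mu^{3im/2}$, so that $s_{i+1}=\mu^{3m}s_i^2$. We show by induction that
\[
\E[X_i]\,u^{\otimes m}=s_i\,P^{\otimes m}(u^{\otimes m}+e_i)+O(\eta).
\]
Here $e_i$ is supported on $(S')^m$ and has norm $o(1)$, and $O(\eta)$ denotes an error of that norm. This holds for $i=0$ with $e_0=0$.

By (P1), $\E D_{2m}=\diag(g)^{\otimes2m}=\mu^{2m}\Pi_S^{\otimes2m}+O(\eta)$. Also $\Pi_SP=\Pi_{S'}P$. The three random factors in \eqref{eq:rec} are independent, so
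\[
\E[X_{i+1}]\,u^{\otimes2m}=\mu^{2m}s_i^2\,P^{\otimes2m}\,T^{\otimes m}(u^{\otimes m}+e_i)^{\otimes2}+O(\eta),
\]
where the $s$th copy of $T$ acts on coordinates $s$ and $m+s$. By Lemma~\ref{lem:gadget}, the vector $T^{\otimes m}(u^{\otimes m}+e_i)^{\otimes2}$ has the form $\mu^m(u^{\otimes2m}+e_{i+1})$. This completes the induction.

Finally, $\E\ip{X_i,\one_S^{\otimes2m}}=k'^m\ip{u^{\otimes m},\E[X_i]u^{\otimes m}}$. The lemma follows from $\norm{Pu-u}=o(1)$ and $\eta=o(s_i)$.
\end{proof}

Next we show that both projections in \eqref{eq:rec} shrink the noise almost as much as if it were isotropic.

\begin{lemma}\label{lem:noise}
Let $m\le2^r$, $N=n^m$, $Q=P^{\otimes m}$ and $\theta=(\omega\mu^{-\xi})^m$. Let $X$ be a random $N\times N$ matrix with $\norm X\le1$ and $\E\norm X_F^2\le\tau N$, where $\mu^{O(1)}\le\tau\le1$. Let $X'$ be an independent copy of $X$, and let $D_m$ be independent of $X$. Then
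\begin{enumerate}
\item[(a)] $\E\norm{QD_mX}_F^2=O(\theta\tau N)$,
\item[(b)] $\E\norm{(Q\otimes Q)\Delta_m(X\otimes X')}_F^2=O(\theta^2\tau^2N^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma=\E XX^T$ and $R=Q\circ\Sigma$. Then $0\preceq\Sigma\preceq I$, $\tr\Sigma\le\tau N$ and $R\succeq0$. The rows of $Q$ and $\Sigma$ have norm at most $1$. By Cauchy--Schwarz, every row of $R$ has $\ell_1$ norm at most $1$. Note that $\theta\ge\mu^{O(1)}$.

\smallskip\noindent\emph{Part (a).} The left side equals $\sum_{J,L}R_{JL}(C^{\otimes m})_{JL}$. By \eqref{eq:Lambda}, $Q_{JJ}\le\omega^m$, so the terms with $J=L$ contribute at most $\omega^m\tau N$. If $J\ne L$ and no coordinate of $J$ lies in $S$, then $|(C^{\otimes m})_{JL}|\le\eta$ by (P1). At most $mkN/n=O(\eta N)$ tuples $J$ have a coordinate in $S$. So the remaining terms contribute $O(\eta N)=O(\theta\tau N)$.

\smallskip\noindent\emph{Part (b).} With $\bW=W^{\otimes m}$, the left side equals
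\[
\sum_{J,L,J',L'}R_{JL}R_{J'L'}\bW_{JJ'}\bW_{LL'}=\tr(R\bW R\bW).
\]
We will dominate $R$ by a diagonal matrix plus a remainder that has small Frobenius norm and moderate row sums.

Let $H$ be the diagonal matrix with entries $\Sigma_{JJ}+\tau$. Then $\tau I\preceq H\preceq2I$ and $\tr H\le2\tau N$. Let $A=H^{-1/2}RH^{-1/2}$. By \eqref{eq:Lambda} and the Schur product theorem, $R\preceq\omega^m\,\Lambda^{\otimes m}\circ\Sigma$. The diagonal part of $\Lambda^{\otimes m}\circ\Sigma$ is at most $H$, and its off-diagonal part has Frobenius norm at most $2\eta\norm\Sigma_F\le2\eta\sqrt N$. Therefore
\[
0\preceq A\preceq\omega^m(I+A'),\qquad\text{with }\norm{A'}_F^2\le4\eta^2N/\tau^2 .
\]
So at most $4\eta^2N/\tau^2$ eigenvalues of $A$ exceed $2\omega^m$, and none exceeds $1/\tau$.

Choose a positive integer $q=O(1)$ with $\mu^{\xi q}\le\tau^2$. Since $z\le\theta+\theta(z/\theta)^q$ for all $z\ge0$, we have
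\[
R\preceq\theta H+B,\qquad\text{where }B=\theta\,H^{1/2}(A/\theta)^qH^{1/2}.
\]
The rows of $B$ have $\ell_1$ norm at most $\mu^{-O(1)}$, because those of $R$ have $\ell_1$ norm at most $1$. The bounds on the eigenvalues of $A$ give
\[
\norm B_F^2\le4\theta^2\big((2\mu^{\xi m})^{2q}+\eta^2\mu^{-O(1)}\big)N=O(\theta^2\tau^4N).
\]
Since $\bW^2\preceq16^mN\Lambda^{\otimes m}$, it follows that
\[
\norm{B\bW}_F^2\le16^mN\tr(B^2\Lambda^{\otimes m})\le16^mN\Big(\norm B_F^2+2\eta\sum_{J,L}|(B^2)_{JL}|\Big)=O(\theta^2\tau^4N^2).
\]
The function $R\mapsto\tr(R\bW R\bW)$ is monotone on positive semidefinite matrices. The entries of $\bW$ have absolute value at most $1$, so $\norm{H\bW}_F\le2N$. Hence
\[
\tr(R\bW R\bW)\le\theta^2(\tr H)^2+2\theta\norm{H\bW}_F\norm{B\bW}_F+\norm{B\bW}_F^2=O(\theta^2\tau^2N^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The running time is polynomial because $r$ and $\gamma$ are constants. By Lemma~\ref{lem:finish} and Observation~\ref{obs:prune}, it suffices to show that step 3 tries a hint. Suppose that neither $\one_V$ nor $\one_{U_0}$ is one, so that the assumptions made above hold.

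Let $\omega_1=\omega\mu^{-\xi}=O(\mu^{3/2+\xi})$. We have $\norm{X_0}_F^2=\tr P\le\omega_1n$. Suppose that $\E\norm{X_i}_F^2\le\tau_in^m$, where $m=2^i$. Applying Lemma~\ref{lem:noise}(b), and then Lemma~\ref{lem:noise}(a) with $2m$ in place of $m$, we may take $\tau_{i+1}=\Theta(\omega_1^{4m}\tau_i^2)$. By induction we may take $\tau_i=\Theta(\omega_1^{(2i+1)m})$, which stays in the range that the lemma requires. So for $m=2^r$,
\[
\E\norm{X_r}_F=O\big((\sqrt n\,\mu^{(3/2+\xi)r})^m\big).
\]
By Lemma~\ref{lem:signal}, $k'\ge\sqrt n/2$ and $\xi r\ge17$,
\[
\frac{\E\ip{X_r,\one_S^{\otimes2m}}}{\E\norm{X_r}_F}=\Omega(\mu^{-17m})>\mu^{-16m}.
\]
Thus some assignment of the guesses has $\ip{X_r,\one_S^{\otimes2m}}>\mu^{-16m}\norm{X_r}_F$. By Lemma~\ref{lem:slice} with $t=2m$, one of the slices of this $X_r$ is a hint.
\end{proof}

\begin{thebibliography}{PWBM18}\small
\bibitem[AKS98]{AKS98} N.~Alon, M.~Krivelevich and B.~Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures \& Algorithms}, 1998.
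\bibitem[BB20]{BB20} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020. arXiv:2005.08099; see also arXiv:1908.06130.
\bibitem[BBKS24]{BBKS24} J.~B{\l}asiok, R.-D.~Buhai, P.~K.~Kothari and D.~Steurer. Semirandom planted clique and the restricted isometry property. \emph{FOCS}, 2024. arXiv:2404.14159.
\bibitem[BKS23]{BKS23} R.-D.~Buhai, P.~K.~Kothari and D.~Steurer. Algorithms approaching the threshold for semi-random planted clique. \emph{STOC}, 2023. arXiv:2212.05619.
\bibitem[BKW20]{BKW20} A.~S.~Bandeira, D.~Kunisky and A.~S.~Wein. Computational hardness of certifying bounds on constrained PCA problems. \emph{ITCS}, 2020.
\bibitem[CMY20]{CMY20} Y.~Cherapanamjeri, S.~Mohanty and M.~Yau. List decodable mean estimation in nearly linear time. \emph{FOCS}, 2020. arXiv:2005.09796.
\bibitem[CSV17]{CSV17} M.~Charikar, J.~Steinhardt and G.~Valiant. Learning from untrusted data. \emph{STOC}, 2017.
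\bibitem[CX16]{CX16} Y.~Chen and J.~Xu. Statistical-computational tradeoffs in planted problems and submatrix localization with a growing number of clusters and submatrices. \emph{JMLR}, 2016.
\bibitem[DK22]{DK22} I.~Diakonikolas and D.~M.~Kane. Non-Gaussian component analysis via lattice basis reduction. \emph{COLT}, 2022.
\bibitem[DKNS20]{DKNS20} T.~d'Orsi, P.~K.~Kothari, G.~Novikov and D.~Steurer. Sparse PCA: algorithms, adversarial perturbations and certificates. \emph{FOCS}, 2020.
\bibitem[Fei21]{Fei21} U.~Feige. Introduction to semirandom models. In \emph{Beyond the Worst-Case Analysis of Algorithms}. Cambridge University Press, 2021.
\bibitem[FK01]{FK01} U.~Feige and J.~Kilian. Heuristics for semirandom graph problems. \emph{J. Comput. Syst. Sci.}, 2001.
\bibitem[GW25]{GW25} V.~Guruswami and H.-P.~Wang. Semirandom planted clique via 1-norm isometry property. arXiv:2506.17916, 2025.
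\bibitem[HWX16]{HWX16} B.~Hajek, Y.~Wu and J.~Xu. Semidefinite programs for exact recovery of a hidden community. \emph{COLT}, 2016.
\bibitem[JV26]{JV26} H.~Jia and A.~Vijayaraghavan. Low-degree method fails to predict robust subspace recovery. arXiv:2603.02594, 2026.
\bibitem[KL20]{KL20} Y.~Khanna and A.~Louis. Planted models for the densest $k$-subgraph problem. arXiv:2004.13978, 2020.
\bibitem[KLP22]{KLP22} A.~Kumar, A.~Louis and R.~Paul. Exact recovery algorithm for planted bipartite graph in semi-random graphs. arXiv:2205.03727, 2022.
\bibitem[MMT20]{MMT20} T.~McKenzie, H.~Mehta and L.~Trevisan. A new algorithm for the robust semi-random independent set problem. \emph{SODA}, 2020. arXiv:1808.03633.
\bibitem[MPW16]{MPW16} A.~Moitra, W.~Perry and A.~S.~Wein. How robust are reconstruction thresholds for community detection? \emph{STOC}, 2016.
\bibitem[MW21]{MW21} C.~Mao and A.~S.~Wein. Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081, 2021.
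\bibitem[PWBM18]{PWBM18} A.~Perry, A.~S.~Wein, A.~S.~Bandeira and A.~Moitra. Optimality and sub-optimality of PCA I: Spiked random matrix models. \emph{Ann. Statist.}, 2018.
\bibitem[SCV18]{SCV18} J.~Steinhardt, M.~Charikar and G.~Valiant. Resilience: a criterion for learning in the presence of arbitrary outliers. \emph{ITCS}, 2018. arXiv:1703.04940.
\bibitem[Ste17]{Ste17} J.~Steinhardt. Does robustness imply tractability? A lower bound for planted clique in the semi-random model. arXiv:1704.05120, 2017.
\bibitem[Tal96]{Tal96} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.}, 1996.
\bibitem[Ver18]{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem[ZSWB22]{ZSWB22} I.~Zadik, M.~J.~Song, A.~S.~Wein and J.~Bruna. Lattice-based methods surpass sum-of-squares in clustering. \emph{COLT}, 2022.
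\end{thebibliography}

\appendix
\section{Omitted proofs}

\subsection{Proof of Observation~\ref{obs:prune}}\label{app:prune}

Let $\ell=4\e^{-2}\ln n$, and write $e(\cdot,\cdot)$ for the number of edges between two disjoint sets. For distinct $k$-sets $T,T'$ with $L=T\cap T'$, say that $T'$ \emph{beats} $T$ if $|L|\ge\ell$ and $e(L,T'\setminus T)\ge e(L,T\setminus T')$. Remove every set that is beaten by another set of the original list.

Fix $T'$ with $|T'\setminus S|=q\ge1$. Whether $T'$ beats $S$ depends only on pairs that meet $S$, and step 5 can only help $S$. By Hoeffding's inequality, $T'$ beats $S$ before step 5 with probability at most $\exp(-\e^2\ell q)=n^{-4q}$. There are at most $n^{2q}$ such sets $T'$. So with high probability no $k$-set beats $S$.

If two sets share at least $\ell$ vertices, one of them beats the other. Hence any $p$ surviving sets cover at least $pk-p^2\ell/2$ vertices. Since $k^2\gg n\ell$, this exceeds $n$ for $p=\lceil2n/k\rceil$. So at most $2n/k$ sets survive.\qed

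\subsection{Proof of Proposition~\ref{prop:lowdeg}}\label{app:lowdeg}

\paragraph{Polynomials in $M$.}
This step follows the calculation of \cite{MW21}. Let $h_\ell$ be the orthonormal Hermite polynomials and $\hat y_\ell=\E h_\ell(y_1)$. Since $y_1$ is symmetric with variance $1$, we have $\hat y_1=\hat y_2=\hat y_3=0$. For $\ell\ge4$, bounding the moments of $y_1$ gives $\hat y_\ell^2\le O(\ell)^\ell\rho^{2-\ell}$.

Given the first row $c$ of $O$, the likelihood ratio of $H_1$ to $H_0$ is $\prod_i\sum_\ell\hat y_\ell h_\ell(\ip{c,v_i})$. For a standard Gaussian $v$, the expectation $\E h_\ell(\ip{c,v})h_{\ell'}(\ip{c',v})$ equals $\ip{c,c'}^\ell$ if $\ell=\ell'$, and $0$ otherwise. So the part of the likelihood ratio in degrees $1$ to $D'$ has squared norm
\[
\sum_{m=1}^{D'}\E\ip{c,c'}^m\sum_{\ell_1+\dots+\ell_n=m}\ \prod_i\hat y_{\ell_i}^2,
\]
where $c,c'$ are independent uniform unit vectors. A nonzero term has $p\le m/4$ nonzero indices $\ell_i$. There are at most $n^p2^m$ such terms, each at most $O(m)^m\rho^{2p-m}$. Using $n\rho^2\ge1$ and $\E\ip{c,c'}^m\le(m/d)^{m/2}$, the sum is at most
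\[
\sum_{m=1}^{D'}\Big(O(m^{3/2})\,\big(\sqrt n/(\rho d)\big)^{1/2}\Big)^m,
\]
which is $o(1)$ for $D'\le n^{\delta/4}$. By Cauchy--Schwarz, every polynomial $F(M)$ of degree at most $n^{\delta/4}$ satisfies
\begin{equation}\label{eq:lowdegM}
|\E_{H_1}F-\E_{H_0}F|\le o(1)\,(\E_{H_0}F^2)^{1/2}.
\end{equation}

\paragraph{Polynomials in the graph.}
Let $D=\lfloor n^{\delta/10}\rfloor$. We may assume that $f$ is multilinear of degree at most $D$ and that $\E_{H_0}f^2=1$. Given $M$, the edges are independent with probabilities $\psi(z_{ij})$, where $z_{ij}=b\ip{v_i,v_j}$ and $\psi(z)=\Pr[z+s\zeta>\e]$. So $F(M)=\E[f\mid M]$ is $f$ evaluated at the numbers $\psi(z_{ij})$, and $\E_{H_0}F^2\le1$.

Under $H_0$, all $\psi(z_{ij})$ lie in $[1/4,3/4]$ with high probability. Hence some such $M$ has $\E[f^2\mid M]\le2$. Expanding $f$ in the orthonormal basis of that product measure shows that the absolute values of its monomial coefficients sum to $n^{O(D)}$.

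Let $\psi_L$ be the Taylor polynomial of $\psi$ at $0$ of degree $L$. The derivatives of $\psi$ satisfy $\sup|\psi^{(j)}|\le O(1)^jj!$, so $|\psi(z)-\psi_L(z)|\le O(|z|)^{L+1}$ for all real $z$. Under either hypothesis, the $L^q$ norm of $z_{ij}$ is $O(q(b\sqrt d+\e))\le qn^{-\delta}$, by \eqref{eq:params}.

Take $L=KD$ for a large constant $K$. Then $\psi(z_{ij})-\psi_L(z_{ij})$ has $L^{2D}$ norm at most $n^{-\delta L/2}$. Let $F_L$ be $f$ evaluated at the numbers $\psi_L(z_{ij})$. Applying H\"older's inequality to each monomial, $F-F_L$ has $L^2$ norm at most $n^{O(D)}\cdot2Dn^{-\delta L/2}=o(1)$ under both hypotheses. Finally, $F_L$ is a polynomial in $M$ of degree at most $2DL\le n^{\delta/4}$, so \eqref{eq:lowdegM} applies to it.\qed

\section{Standard inequalities}\label{app:facts}

We use Hoeffding's inequality, and the fact that an $L$-Lipschitz function of a standard Gaussian vector is subgaussian with variance proxy $L^2$. For these and for background on the next two facts, see \cite{Ver18}.

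\begin{fact}\label{fact:norm}
Let $A$ be a $p\times q$ matrix with independent centered entries, each standard Gaussian or bounded by $2$ in absolute value. Then $\norm A=O(\sqrt p+\sqrt q+t)$ with probability at least $1-2e^{-t^2}$. By splitting along the diagonal, the same bound holds, up to constants, for a fixed $p\times q$ submatrix of a symmetric matrix with such entries.
\end{fact}

\begin{fact}\label{fact:sphere}
Let $u$ be uniform on the unit sphere of $\R^p$, and let $v$ be a fixed unit vector. Then $\ip{u,v}$ is symmetric, and
\[
\E\ip{u,v}^{2m}=\frac{(2m-1)!!}{p(p+2)\cdots(p+2m-2)}\le\frac{(2m-1)!!}{p^m}.
\]
In particular, $\Pr[\,|\ip{u,v}|\ge t/\sqrt p\,]\le2e^{-t^2/2}$.
\end{fact}

\begin{fact}[Talagrand \cite{Tal96}]\label{fact:talagrand}
Let $X$ be a random vector and $\Gamma$ a standard Gaussian vector in the same Euclidean space. There is a coupling with $\E\norm{X-\Gamma}^2\le2\KL(X\,\|\,\Gamma)$.
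\end{fact}

\end{document}
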